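\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,geometry,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Switching sets of time-optimal trajectories:\\ stable chattering and positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer two questions from Agrachev's list of open problems, both on time-optimal trajectories of the system $\dot q=f(q)+ug(q)$, $|u|\le1$. First, in every dimension $n\ge4$ there is a non-empty open set of smooth pairs $(f,g)$ having a time-optimal trajectory with accumulating switchings. For $n\ge14$ and a generic pair, such a trajectory starts from every point of an open dense set. Second, there are a polynomial system on $\R^7$ and two points such that every time-optimal trajectory joining them has a switching set of positive Lebesgue measure. Both proofs treat trajectories as admissible paths in a higher tangent bundle, which resembles the approach to higher-order variational problems of J\'o\'zwikowski and Rotkiewicz.
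\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

\paragraph{Motivations.}
Let $f$ and $g$ be smooth vector fields on an $n$-dimensional manifold $M$, and consider the control system
\begin{equation}\label{eqn:system}
\dot q=f(q)+u\,g(q),\qquad |u|\le1,
\end{equation}
with measurable controls $u$. A \emph{switching} of a trajectory is a time in no neighbourhood of which the trajectory is smooth. Fuller \cite{Fuller} discovered that the switchings of an optimal trajectory can accumulate. Nothing can be said about the switching set for arbitrary smooth pairs, so one assumes that $(f,g)$ is either generic or real analytic. Problem I of Agrachev's list \cite{Agrachev} contains the following two questions, one for each assumption.

\medskip
{\bf Problem A:} Are there, in high enough dimension, time-optimal trajectories with accumulating switchings which no $C^\infty$-small perturbation of $(f,g)$ can eliminate?

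\medskip
{\bf Problem B:} Let $f$ and $g$ be real analytic. If two points are joined by a time-optimal trajectory, are they joined by one with at most countably many switchings? Can one at least avoid a switching set of positive measure?

\paragraph{Our results.}
The answer to Problem A is positive, and both answers in Problem B are negative. More precisely:
\begin{itemize}
\item On every manifold of dimension $n\ge4$ there is a non-empty open set of pairs $(f,g)$, each of which has a time-optimal trajectory with infinitely many switchings (Theorem \ref{thm:open}).
\item Such a trajectory starts from every point at which the fourteen basic brackets of $f$ and $g$ of length at most five are linearly independent. For $n\ge14$ and a generic pair, these points form an open dense set (Theorem \ref{thm:generic}).
\item For every $\eps>0$ there are a polynomial pair on $\R^7$ and two points, joined by a time-optimal trajectory, such that the switchings of \emph{every} such trajectory fill at least the fraction $1-\eps$ of its time interval (Theorem \ref{thm:measure}).
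\end{itemize}
The trajectories in the first two statements are the only time-optimal ones between their endpoints. The remaining question of \cite[Problem I]{Agrachev}, on generic systems in dimension three, is not settled here.

\paragraph{The method.}
J\'o\'zwikowski and Rotkiewicz \cite{JR} describe a higher-order variational problem by two pieces of data. The first is a class of admissible paths, which are jet lifts. The second is a relation attaching to each variation a \emph{generator}, from which all derivatives are then removed by integration by parts. They also stress that reducing a map produces, in general, only a relation.

For Problem A we apply a similar integration by parts to the \emph{finite} difference of two trajectories and to the non-linear terms of the cost. All these terms turn out to be controlled by one scalar generator, and this proves optimality. For Problem B we reduce a flow to an algebraic relation on a second tangent bundle. The admissible paths of this relation can branch, and the branching is used to run a small computation. Only the simplest higher algebroids, the bundles $\T^k\R$, are needed, and no theorem of \cite{JR} is invoked.

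\paragraph{State of research.}
Kupka \cite{Kupka} and Zelikin and Borisov \cite{ZB} constructed \emph{extremals} with accumulating switchings which persist under perturbations. The seven conditions in Definition \ref{def:fuller_point} come from their work. Optimality is proved in \cite{ZB} for special classes of systems, but, as noted in \cite{Agrachev}, it was unknown for the persistent extremals. In the opposite direction, generic planar systems have no accumulation of switchings \cite{Sussmann_plane}, and in dimension three there is none away from a set of positive codimension \cite{AS}. Boarotto and Sigalotti \cite{BS} proved that, in any dimension, the switching sets of a generic pair are countable. Theorem \ref{thm:open} shows that ``countable'' cannot be replaced by ``finite'' when $n\ge4$.

In the analytic case, Sussmann \cite{Sussmann_weak} proved that one can choose a time-optimal trajectory whose switching set is nowhere dense. Some further restrictions are listed in \cite{Agrachev}. Theorem \ref{thm:measure} shows that ``nowhere dense'' cannot be replaced by ``of measure zero''. For the related problem of sub-Riemannian geodesics, a minimizer of an analytic structure with an interior singular point was recently found in \cite{RSS}. We know of no earlier solution of Problem A or B.

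Several tools used below are borrowed. In control theory, passing from a variation of the control to its primitives is known as Goh's transformation \cite{Goh}. Growth estimates derived from simple zeros of the switching function appear in \cite{Felgenhauer}. Algebraic differential equations solved by chains of bumps go back to Rubel \cite{Rubel} and Duffin \cite{Duffin}. The Appendix follows Rothschild and Stein \cite{RS}.

\paragraph{Outline of the paper.}
Section \ref{sec:prelim} introduces second-order pairs and their Fuller points. Section \ref{sec:optimal} proves that an optimal trajectory with accumulating switchings leaves every Fuller point close to a model one. We solve Problem A in Section \ref{sec:stable}, using a rescaling lemma proved in Appendix \ref{app:nilpotent}. Problem B is solved in Section \ref{sec:measure}, which depends only on Subsection \ref{ssec:notation}.

The following example will guide the first part of the paper.

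\begin{ex}[Fuller's problem with a clock]\label{ex:main}
On $\R^4$ with coordinates $(t,x,y,z)$ put
$$f=L^{-1}(\pa_t+y\pa_x+x\pa_z),\qquad g=L^{-1}\pa_y,\qquad L=1+\tfrac12x^2.$$
If a trajectory is parametrized by $t$, then $x''=u$, and its duration is $\int(1+\frac12x^2)\dd t$. Optimality is easy to verify here, because the equation is linear and the cost is convex. Both features disappear under a perturbation. In Section \ref{sec:stable} we shall see that adding three small monomials to $L$ gives a pair for which optimal accumulation of switchings is stable.
\end{ex}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation, basic constructions}\label{ssec:notation}

\paragraph{Trajectories and clocks.}
A trajectory of \eqref{eqn:system} is \emph{time-optimal} if no trajectory joins its endpoints in a shorter time. We call it \emph{chattering} if its control is piecewise constant with values $\pm1$ away from the initial time, and its switchings accumulate at the initial time.

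Suppose that in coordinates $(t,q)$ we have $f=L^{-1}(\pa_t+F_0)$ and $g=L^{-1}F_1$, where $L>0$ and $F_0,F_1$ are tangent to the levels of $t$. Then $t$ increases along trajectories. They are the graphs of solutions of $q'=F_0+uF_1$, and their duration is
\begin{equation}\label{eqn:duration}
J=\int L(t,q(t))\dd t.
\end{equation}
A prime will always denote the derivative with respect to the clock $t$.

\paragraph{Admissible paths and generators.}
A path $(x_0,\dots,x_k)$ in the higher tangent bundle $\T^k\R$ is \emph{admissible} if $x_j=x_0^{(j)}$. Its admissible variations in the sense of \cite{JR} are $(w,w',\dots,w^{(k)})$, where the function $w$ is the \emph{generator}. Since $\T^k\R$ is a vector space, the difference of two admissible paths has the same form. If $w$ vanishes at both ends of the interval, then for Lipschitz functions $w$ and $A$
\begin{equation}\label{eqn:parts}
\int Aw'=-\int A'w,\qquad \int Aww'=-\frac12\int A'w^2.
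\end{equation}

\subsection{Second-order pairs and their Fuller points}\label{ssec:second}

Let $B$ be the closed unit ball in $\R^n$, with coordinates $(t,q)$, where $q=(x,y,z)$ and $z\in\R^{n-3}$.

\begin{df}
A pair $(f,g)$ is of \emph{second order} in a chart containing $B$ if, near $B$,
$$f=L^{-1}(\pa_t+y\pa_x+\alpha\pa_y+G\cdot\pa_z),\qquad g=L^{-1}\beta\pa_y,$$
with $\beta,L>0$. The functions $(\alpha,\beta,G,L)$ of $(t,q)$ are its \emph{data}.
\end{df}

Along trajectories of such a pair, $(x,y)$ is an admissible path in $\T\R$, and $x''=\alpha+\beta u$, $z'=G$.

\begin{lem}\label{lem:form}
Let $(f_0,g_0)$ be of second order on a ball around $B$. Every pair $C^\infty$-close to $(f_0,g_0)$ on that ball is of second order in a chart close to the original one, with data $C^\infty$-close on $B$ to those of $(f_0,g_0)$.
\end{lem}
\begin{proof}
Let $\tilde t,\tilde x,\tilde z$ be the first integrals of $g$ which agree with $t,x,z$ on $\{y=0\}$. Put $L=1/f(\tilde t)$ and $\tilde y=L\,f(\tilde x)$. These functions depend continuously on the pair, and for $(f_0,g_0)$ they give back the original coordinates. So they form a chart for nearby pairs. The data in this chart are $\alpha=Lf(\tilde y)$, $\beta=Lg(\tilde y)$, $G=Lf(\tilde z)$ and $L$.
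\end{proof}

\paragraph{The Hamiltonian system.}
Let $\lambda=(\xi,\eta,p)$ be the variables conjugate to $q=(x,y,z)$, and set
$$K=p\cdot G-L,\qquad H_0=\xi y+\eta\alpha+K,\qquad H_1=\eta\beta,\qquad H=H_0+uH_1.$$
Write $\vec H=H_\lambda\cdot\pa_q-H_q\cdot\pa_\lambda$, and put $D_0=\pa_t+\vec H_0$, $D_1=\vec H_1$. By a \emph{lift} we mean an integral curve of $D_0+u(t)D_1$, for some control $u$ with $|u|\le1$. It projects to a trajectory.

\begin{df}\label{def:fuller_point}
A \emph{Fuller point} is a common zero $(t,q,\lambda)$ of the seven functions
$$\ph_j=D_0^jH_1\quad(j=0,1,2,3),\qquad \psi_0=D_1\ph_1,\qquad\psi_1=D_0\psi_0,\qquad\psi_2=D_1\psi_0.$$
\end{df}

Clearly $D_1\ph_0=0$. The field $[D_0,D_1]=\vec\ph_1$ annihilates $\ph_1$, so $D_1\ph_2=\psi_1$. Hence along every lift
\begin{equation}\label{eqn:chain}
\ph_0'=\ph_1,\qquad\ph_1'=\ph_2+u\psi_0,\qquad\ph_2'=\ph_3+u\psi_1,\qquad\psi_0'=\psi_1+u\psi_2.
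\end{equation}

\begin{lem}\label{lem:Kyy}
On bounded sets, with $C$ depending only on the $C^6$-norm of the data and on $\min\beta$,
$$|K_{yy}|\le C(|\psi_0|+|\ph_0|+|\ph_1|),\qquad |K_{yyy}|\le C(|\psi_2|+|\psi_0|+|\ph_0|+|\ph_1|).$$
\end{lem}
\begin{proof}
Let $\chi=\xi+K_y$. We have $\ph_0=\beta\eta$ and $\ph_1\equiv-\beta\chi$ modulo $\eta$, so the pairs $(\ph_0,\ph_1)$ and $(\eta,\chi)$ generate the same ideal. Modulo $\eta$ we have $D_1\equiv\beta\pa_y$; in particular $D_1\eta\equiv0$ and $D_1\chi\equiv\beta K_{yy}$. Therefore $\psi_0\equiv-\beta^2K_{yy}$ modulo $(\eta,\chi)$, and $\psi_2\equiv-\beta^3K_{yyy}$ modulo $(\eta,\chi,K_{yy})$.
\end{proof}

\section{Optimality of chattering extremals}\label{sec:optimal}

This section contains the analytic part of the solution of Problem A. We construct an extremal which leaves a Fuller point at the fastest possible rate, and then compare it with an arbitrary trajectory.

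\begin{df}
A \emph{Fuller model} consists of data $(0,1,G^\circ,L^\circ)$, independent of $z$, and a vector $p^\circ$ such that
$$p^\circ\cdot G^\circ-L^\circ=-1-\tfrac12x^2.$$
We write $\lambda^\circ=(0,0,p^\circ)$.
\end{df}

Example \ref{ex:main} is a Fuller model with $p^\circ=0$. In any model $D_0$ and $D_1$ are tangent to $\{p=p^\circ\}$, and on this set
\begin{equation}\label{eqn:model}
(\ph_0,\ph_1,\ph_2,\ph_3)=(\eta,-\xi,-x,-y),\qquad\psi_0=\psi_1=\psi_2=0.
\end{equation}

\begin{thm}\label{thm:local}
For every Fuller model there is $\eps>0$ with the following property. Let a pair on $M$ be of second order in some chart, with data within $\eps$ of the model in $C^6(B)$. Let $(t_0,q_0,\lambda_0)$ be a Fuller point of this pair within $\eps$ of $(0,0,\lambda^\circ)$. Then a chattering trajectory starts from $(t_0,q_0)$, and it is the only time-optimal trajectory between its endpoints.
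\end{thm}

The proof occupies the rest of the section. We write $t$ for $t-t_0$ and work on $[0,T]$ with $T=\eps$. The positive constants $C$ and $c$, and those in $O(\cdot)$, depend only on the model. The number $\eps$ is decreased finitely many times.

\paragraph{A priori bounds.}
A lift starting at the Fuller point stays within $C\eps$ of $(0,0,\lambda^\circ)$. By \eqref{eqn:model}, along such a lift
\begin{equation}\label{eqn:top}
\ph_3'=-u+O(\eps),\qquad\psi_1'=O(\eps),\qquad\psi_2'=O(\eps).
\end{equation}
Integrating \eqref{eqn:top} and \eqref{eqn:chain} gives
\begin{equation}\label{eqn:upper}
|\psi_1|+|\psi_2|\le C\eps t,\qquad|\psi_0|\le C\eps t^2,\qquad|\ph_j|\le Ct^{4-j}.
\end{equation}
If $u$ is constant on $[0,\sigma]$, the same integration gives
\begin{equation}\label{eqn:bang}
\ph_j=-u\,\frac{t^{4-j}}{(4-j)!}+O(\eps t^{4-j})\qquad\text{on }[0,\sigma].
\end{equation}
Finally, $V=\ph_1\ph_2-\ph_0\ph_3$ satisfies
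\begin{equation}\label{eqn:V}
V'=\ph_2^2+u\ph_0+O(\eps t^4).
\end{equation}

\paragraph{The extremal.}

\begin{lem}\label{lem:extremal}
There is a lift $(q^*,\lambda)$ on $[0,T]$, starting at the Fuller point, whose control $u^*$ is chattering and satisfies $u^*\ph_0=|\ph_0|$. Moreover, for $0<\theta\le T/2$ and $\mu>0$,
\begin{equation}\label{eqn:sublevel}
\big|\{t\in[\theta,2\theta]:|\ph_0(t)|\le\mu\}\big|\le C\mu\,\theta^{-3}.
\end{equation}
\end{lem}
\begin{proof}
We first claim that there is an absolute constant $\delta_0\in(0,1)$ with the following property. If Lipschitz functions $\chi_0,\dots,\chi_3$ on $[0,1]$ satisfy
$$\chi_0'=\chi_1,\quad|\chi_1'-\chi_2|\le\delta_0,\quad|\chi_2'-\chi_3|\le\delta_0,\quad|\chi_3'|\le2,\quad(\chi_1\chi_2-\chi_0\chi_3)(0)\ge1,$$
then $\int_0^1(\chi_2^2+|\chi_0|)\ge\delta_0$.

Otherwise take counterexamples with $\delta_0\to0$. The function $\chi_2$ is bounded in $L^2$ and differs from $s\mapsto\chi_2(0)+\chi_3(0)s$ by a bounded amount. So $\chi_2(0)$ and $\chi_3(0)$ are bounded. The $L^1$-bound on $\chi_0$ then bounds $\chi_0(0)$ and $\chi_1(0)$ in the same way. A subsequence converges uniformly, and in the limit $\chi_0=\chi_2=0$. This contradicts the inequality at $0$ and proves the claim.

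Fix $\kappa>0$ with $(1+\kappa)^5\le1+\delta_0/2$. For $0<\sigma<T$, take a lift with $u=1$ on $[0,\sigma]$ and $u\ph_0=|\ph_0|$ on $[\sigma,T]$. It exists because the last condition defines an upper semicontinuous differential inclusion with non-empty compact convex values \cite[\S7]{Filippov}. By \eqref{eqn:bang},
$$V(\sigma)=\big(\tfrac1{24}+O(\eps)\big)\sigma^5\ge(\kappa\sigma)^5.$$

Suppose that $V(t)\ge(\kappa t)^5$ at some $t\ge\sigma$, and put $\ell=\kappa t$. By \eqref{eqn:V}, $V\ge\ell^5/2$ on $[t,t+\ell]\cap[0,T]$ when $\eps$ is small. If $t+\ell\le T$, then by \eqref{eqn:chain}, \eqref{eqn:top} and \eqref{eqn:upper} the claim applies to $\chi_j(s)=\ell^{j-4}\ph_j(t+\ell s)$. Thus
$$V(t+\ell)\ge(1+\delta_0)\ell^5-C\eps\ell t^4\ge(1+\delta_0/2)\ell^5\ge\big(\kappa(t+\ell)\big)^5.$$
By induction, $V(t)\ge\frac14\kappa^5t^5$ on $[\sigma,T]$.

Now let $\sigma\to0$. Along a subsequence the lifts converge uniformly and the controls converge weakly-$*$. The equations are affine in $u$, so the limit is a lift. It satisfies $u^*\ph_0=|\ph_0|$ and $V\ge\frac14\kappa^5t^5$. In view of \eqref{eqn:upper},
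\begin{equation}\label{eqn:simple}
|\ph_0|+t|\ph_1|\ge ct^4\qquad\text{on }[0,T].
\end{equation}
Hence the zeros of $\ph_0$ in $(0,T]$ are simple, and $u^*=\operatorname{sign}\ph_0$ switches at each interior one. If $u^*$ were constant near $0$, then \eqref{eqn:bang} would give $u^*\ph_0<0$ there. So $u^*$ is chattering.

Estimate \eqref{eqn:sublevel} is trivial for $\mu\ge c\theta^4/2$. For smaller $\mu$, \eqref{eqn:simple} gives $|\ph_1|\ge c\theta^3/4$ on the set in question. On $[\theta,2\theta]$ the function $\ph_1$ is $C\theta^2$-Lipschitz. Cut this interval into a bounded number of pieces on which $\ph_1$ oscillates by at most $c\theta^3/8$. On each piece that meets the set, $\ph_0$ is monotone with $|\ph_0'|\ge c\theta^3/8$. This gives \eqref{eqn:sublevel}.
\end{proof}

\paragraph{Estimates by the generator.}
The trajectory $q^*$ has duration at most $C\eps$. A competitor with the same endpoints and no greater duration therefore stays within $C\eps$ of the origin of the chart. By Subsection \ref{ssec:notation}, it is the graph of a path $q$ on $[0,T]$, with some control $u$. Write
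$$\delta u=u-u^*,\qquad\delta q=q-q^*=(w,v,\delta z),\qquad e=(w,\delta z).$$
Then $v=w'$, and $\delta q$ vanishes at $0$ and at $T$. A star on a function will denote its value along $q^*$. Integrals are over $[0,T]$ unless stated otherwise. Put
$$N=\int\big(w^2+|\ph_0||\delta u|\big).$$

\begin{lem}\label{lem:generator}
We have $\int\big(v^4+|e|^2+t^2v^2\big)\le CN$.
\end{lem}
\begin{proof}
Since $|v'|\le C$, formula \eqref{eqn:parts} gives
$$\int v^4=-3\int wv^2v'\le C\Big(\int w^2\Big)^{1/2}\Big(\int v^4\Big)^{1/2}.$$
So $\int v^4\le C\int w^2$. Next,
\begin{equation}\label{eqn:dz}
\delta z'=G_y^*\,v+O(|e|+v^2),
\end{equation}
and $G_y^*$ is $C$-Lipschitz in $t$. Hence $\zeta=\delta z-G_y^*w$ satisfies $\zeta(0)=0$ and $|\zeta'|\le C(|w|+|\zeta|+v^2)$. Gronwall's lemma gives $|\zeta|\le C\int(|w|+v^2)$, and so $\int|e|^2\le C\int w^2$.

It remains to bound $X=\int t^2v^2$. By \eqref{eqn:parts}, $X=\int w^2-\int t^2wv'$. Since $|v'|\le C(|\delta u|+|v|+|e|)$, we get
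\begin{equation}\label{eqn:X}
X\le CN+C\sqrt{NX}+C\int t^2|w||\delta u|.
\end{equation}
Take $I=[\theta,2\theta]$ with $\theta=2^{-j}T$, $j\ge1$, and let $W=\max_I|w|$. If $W>0$, split $I$ according to whether $|\ph_0|$ exceeds $\mu=\theta^2W$. By \eqref{eqn:sublevel},
$$\int_It^2|w||\delta u|\le4\mu\int_I|\delta u|\le4\int_I|\ph_0||\delta u|+C\theta W^2.$$
Also $\theta W^2\le\int_Iw^2+2\int_It|wv|$. Summing over $j$ bounds the last integral in \eqref{eqn:X} by $CN+C\sqrt{NX}$. Therefore $X\le CN$.
\end{proof}

\paragraph{Comparison of durations.}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We evaluate $H$ at the covector $\lambda(t)$ of Lemma \ref{lem:extremal}. Since $\lambda'=-H_q^*$,
$$(\lambda\cdot\delta q)'=H(q,u)-H(q^*,u^*)-H_q^*\cdot\delta q+L(t,q)-L(t,q^*).$$
The left-hand side integrates to zero. By \eqref{eqn:duration},
\begin{equation}\label{eqn:difference}
J(q)-J(q^*)=\int\big(-\delta u\,\eta\,\beta(t,q)-R\big),\qquad R=H(q,u^*)-H(q^*,u^*)-H^*_q\cdot\delta q.
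\end{equation}
As $u^*\ph_0=|\ph_0|$ and $\beta$ is close to $1$, the first term of the integrand is at least $\frac12|\ph_0||\delta u|$.

Write $K=-1-\frac12x^2+k$, where
$$k=(p-p^\circ)\cdot G+p^\circ\cdot(G-G^\circ)-(L-L^\circ).$$
The derivatives of $k$ in $q$ up to order four are $O(\eps)$. The model does not depend on $z$, so $p'=O(\eps)$. Hence $k_{yx}^*$ and $k_{yz}^*$ are $C\eps$-Lipschitz in $t$. Since $|\eta|\le Ct^4$ and $t\le\eps$,
$$R=-\tfrac12w^2+R_k+O(\eps)\big(t^2v^2+|e|^2\big),\qquad R_k=k(q)-k^*-k_q^*\cdot\delta q.$$
Expanding first in $v$ and then in $e$, we obtain
$$R_k=\tfrac12k_{yy}^*v^2+\tfrac16k_{yyy}^*v^3+k^*_{yx}vw+v\,k^*_{yz}\cdot\delta z+O(\eps)\big(v^4+v^2|e|+|e|^2\big).$$
Lemma \ref{lem:Kyy} and \eqref{eqn:upper} give $|k_{yy}^*|\le C\eps t^2$ and $|k_{yyy}^*|\le C\eps t$. So the first two terms are $O(\eps)(t^2v^2+v^4)$.

In the next two terms we remove the derivative from the generator. By \eqref{eqn:parts}, $\int k^*_{yx}vw=O(\eps)\int w^2$. By \eqref{eqn:parts} and \eqref{eqn:dz},
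$$\int v\,k^*_{yz}\cdot\delta z=-\int(k^*_{yz}\cdot G^*_y)\,wv+O(\eps)\int|w|\big(|e|+v^2\big)=O(\eps)\int\big(|e|^2+v^4\big).$$
Lemma \ref{lem:generator} now yields $\int(R+\frac12w^2)=O(\eps)N$. Substituting in \eqref{eqn:difference},
$$J(q)-J(q^*)\ge\big(\tfrac12-C\eps\big)N\ge\tfrac14N.$$
We assumed that $J(q)\le J(q^*)$, so $N=0$. The zeros of $\ph_0$ form a countable set, hence $u=u^*$ almost everywhere and $q=q^*$.
\end{proof}

\section{Stable chattering}\label{sec:stable}

By Theorem \ref{thm:local}, to solve Problem A it is enough to find Fuller points which survive perturbations. We do so in two ways.

\paragraph{Motivating Example \ref{ex:main} revisited.}
In dimension four the space of the variables $(t,q,\lambda)$ has dimension seven, which is exactly the number of equations in Definition \ref{def:fuller_point}.

\begin{thm}\label{thm:open}
Let $\dim M\ge4$. There is a non-empty set of pairs $(f,g)$ on $M$, open in the $C^\infty$-topology, each of which has a chattering trajectory that is the only time-optimal trajectory between its endpoints.
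\end{thm}
\begin{proof}
Take the Fuller model $G^\circ=(x,0,\dots,0)$, $L^\circ=1+\frac12x^2$, $p^\circ=0$, and let $\eps$ be given by Theorem \ref{thm:local}. Keep $\alpha=0$, $\beta=1$, $G=G^\circ$, and replace $L^\circ$ by
$$L=1+\tfrac12x^2+\delta\big(tz_1+\tfrac12z_1y^2+\tfrac1{24}y^4\big).$$
Here $\delta>0$ is so small that the data are within $\eps/2$ of the model. Place this pair in a chart and extend it to $M$ arbitrarily. We have $D_1=\pa_y$ and
$$D_0=\pa_t+y\pa_x+x\pa_{z_1}+(L_x-p_1)\pa_\xi+(L_y-\xi)\pa_\eta+L_{z_1}\pa_{p_1}.$$
Therefore
\begin{gather*}
\ph_0=\eta,\qquad\ph_1=-\xi+\delta\big(z_1y+\tfrac16y^3\big),\qquad\ph_2=p_1-x+\delta xy,\qquad\ph_3=-y+\delta t+\tfrac32\delta y^2,\\
\psi_0=\delta\big(z_1+\tfrac12y^2\big),\qquad\psi_1=\delta x,\qquad\psi_2=\delta y.
\end{gather*}
These functions vanish at the origin, and their Jacobian there with respect to $(t,x,y,z_1,\xi,\eta,p_1)$ is invertible. By Lemma \ref{lem:form} and the implicit function theorem, every sufficiently close pair is of second order, has data within $\eps$ of the model, and has a Fuller point within $\eps$ of the origin. Theorem \ref{thm:local} applies to it.
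\end{proof}

\paragraph{Generic pairs in high dimension.}
The free Lie algebra on two generators has dimensions $2,1,2,3,6$ in degrees $1,\dots,5$. Fix fourteen iterated brackets forming a basis in these degrees. We call a point \emph{free} for $(f,g)$ if the corresponding brackets of $f$ and $g$ are linearly independent at it.

\begin{thm}\label{thm:generic}
From every free point there starts a chattering trajectory which is the only time-optimal trajectory between its endpoints. If $\dim M\ge14$, then for a generic pair the free points form an open dense subset of $M$.
\end{thm}
\begin{proof}
Consider the Fuller model with $L^\circ=1$, $p^\circ=(-1,0,\dots,0)$ and
\begin{equation}\label{eqn:free}
G^\circ=\big(\tfrac12x^2,\ x,\ tx,\ t^2x,\ xy^2,\ y^2,\ ty^2,\ t^2y^2,\ y^3,\ ty^3,\ y^4,\ 0,\dots,0\big).
\end{equation}
By Lemma \ref{lem:nilpotent}, its origin is free. The same lemma gives charts centred at a given free point of $(f,g)$ in which $(\sigma f,\sigma g)$ converges to this model as $\sigma\to0$. Multiplying the pair by $\sigma$ only rescales time. By Lemma \ref{lem:form} we may assume that $(\sigma f,\sigma g)$ is of second order, that its data tend to the model, and that the given point tends to the origin.

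The seven functions of Definition \ref{def:fuller_point} are affine in $\lambda$. For the model they are the pairings of $\lambda$ with the seven basic brackets of length at most four other than $f$. These brackets have no $\pa_t$-component and are independent at the origin. Moreover, the seven functions vanish at $(0,0,\lambda^\circ)$ by \eqref{eqn:model}. Hence for small $\sigma$ there is a Fuller point over the given point, with covector tending to $\lambda^\circ$. Theorem \ref{thm:local} proves the first assertion.

For $n\ge14$, the $4$-jets of pairs at which the fourteen brackets are dependent form an algebraic set. It is proper, as the model shows. The second assertion thus follows from Thom's transversality theorem.
\end{proof}

\section{A switching set of positive measure}\label{sec:measure}

In this section we solve Problem B. We build a system whose useful trajectories are chains of small bumps. A suitable chain saves some time, but only if it spells out the binary digits of its own position. An optimal trajectory then has to use chains near all dyadic rationals, and these chains are too short to cover much of the time interval.

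\begin{thm}\label{thm:measure}
For every $\eps\in(0,1)$ there are polynomial vector fields $f,g$ on $\R^7$ and points $q_0,q_1$ with the following properties.
\begin{enumerate}[(i)]
\item There is a time-optimal trajectory from $q_0$ to $q_1$, and its duration is at most $1$.
\item For every such trajectory, the set of times at which the control has no essential limit has measure at least $1-\eps$. All these times are switchings.
\end{enumerate}
\end{thm}

\subsection{An algebraic relation on $\T^2\R$}

\paragraph{Bumps.}
Let $i\in\{1,2,3,4\}$, $a\ne b$ and $h=b-a$. The \emph{bump of type $i$} with parameters $(a,b)$ is the function
$$x=\rho^3,\qquad\rho=i\,(t-a)(b-t)/h,$$
on the open interval between $a$ and $b$. It has the sign of $h$. With $s=(a+b-2t)/h$ one computes
\begin{equation}\label{eqn:third}
x'''=i^3(15s^3-9s).
\end{equation}
So $|x'''|\le384$. For a positive bump, $x'''$ tends to $6i^3$ at the left end and to $-6i^3$ at the right end.

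The $2$-jet of a bump vanishes at both ends, whatever the parameters. Consequently the flow along bumps reduces on $\T^2\R$ not to a flow, but to a relation which branches at the origin. We now write down its equation. In the coordinates $(x_0,x_1,x_2)$ put
$$Q=\tfrac19(5x_1^2-6x_0x_2),\qquad P_0=\prod_{j=1}^4(Q^3-j^6x_0^4),\qquad\Pi_i=\prod_{j\ne i}\frac{Q^3-j^6x_0^4}{i^6-j^6}.$$
On the $2$-jet of any function $\rho^3$ with $\rho\in C^2$,
\begin{equation}\label{eqn:Q}
Q=\rho^4(\rho'^2-2\rho\rho'').
\end{equation}
Along a bump of type $i$ we thus have $Q=i^2\rho^4$, $P_0=0$, $\Pi_i=\rho^{36}$, and $\Pi_j=0$ for $j\ne i$. Let $\omega_i$ be the positive multiple of $\Pi_i$ for which $\int_a^b\omega_i\dd t=h^{37}$ along these bumps.

\paragraph{Registers and rules.}
We add two variables $r=(r_1,r_2)$, subject to
$$r'=Y:=(\omega_1+\omega_2+\omega_3-\omega_4,\ \omega_3-t\omega_4).$$
To each type of bump we attach a \emph{rule}, given in the middle column below. The last column follows from the rule and from $r'=Y$.
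$$
\begin{array}{c|l|l}
\text{type}&\text{rule}&\text{consequence}\\\hline
1&r(a)=0&r(b)=(h^{37},0)\\
2&r_1(a)=h^{37}&r(b)=r(a)+(h^{37},0)\\
3&r_1(a)=h^{37}&r(b)=r(a)+(h^{37},h^{37})\\
4&r(b)=0&r(a)=\big(h^{37},\,h^{37}(a+b)/2\big)
\end{array}
$$
Inside a bump which obeys its rule, $r_1$ is non-zero and has the sign of $h$.

\begin{lem}\label{lem:P}
There is a polynomial $P\ge0$ in $(t,x_0,x_1,x_2,r)$ with the following property. Let $x\in C^2[0,1]$ vanish at $0$ and $1$, and let $r'=Y$ along the $2$-jet of $x$. Then $P$ vanishes along this path if and only if, on every component of $\{x\ne0\}$, the function $x$ is a bump obeying its rule. In that case $Q$, the $\Pi_i$ and $Y$ vanish on $\{x=0\}$.
\end{lem}
\begin{proof}
Inside a bump of type $i$,
$$\rho=\frac Q{i^2x_0},\qquad\rho'=\frac{x_1}{3\rho^2},\qquad h=\frac{4i\rho}{i^2-\rho'^2},\qquad a=t-\frac{h(i-\rho')}{2i},$$
and no denominator vanishes. Furthermore, $r(a)=r(t)-\int_a^tY$ and $r(b)=r(t)+\int_t^bY$ are polynomials in $t,a,h,h^{-1}$ and $r(t)$. So each scalar condition in the rule of type $i$ is the vanishing of a rational function of $(t,x_0,x_1,x_2,r)$ whose denominator has no zeros inside bumps of type $i$. Let $N_{il}$ be the numerators of these functions, and put
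$$P=P_0^2+\sum_{i,l}(\Pi_iN_{il})^2.$$

Suppose that $P$ vanishes along the path. On a component of $\{x\ne0\}$ let $\rho=x^{1/3}$. By \eqref{eqn:Q} and continuity, $\rho'^2-2\rho\rho''=i^2$ for one fixed $i$. This equation shows that $\rho\in C^3$, and differentiating it gives $\rho'''=0$. Thus $\rho$ is a quadratic polynomial with discriminant $i^2$ which vanishes at both ends of the component. In other words, $x$ is a bump of type $i$. There $\Pi_i\ne0$, so the rule holds.

Conversely, if $x$ consists of bumps obeying their rules, then $P=0$ on $\{x\neq0\}$. A zero of $x$ with $x'\ne0$ would be an end of a bump, which is impossible. Hence $Q$, $P_0$, the $\Pi_i$, $Y$ and $P$ all vanish on $\{x=0\}$.
\end{proof}

\subsection{The system and its optimal trajectories}

\paragraph{The system.}
Put $\delta=\eps/4000$ and
$$\gamma=\delta\,x_0^{11}Q\,\Pi_1-\tfrac14r_1^2.$$
The first term equals $\delta\rho^{73}$ on bumps of type $1$, and vanishes on the other bumps. On $\R^7$, with coordinates $(t,x_0,x_1,x_2,r_1,r_2,z)$, define
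$$f=(1+\gamma)\big(\pa_t+x_1\pa_{x_0}+x_2\pa_{x_1}+Y\cdot\pa_r+P\pa_z\big),\qquad g=384\,(1+\gamma)\,\pa_{x_2}.$$
Let $q_0=0$ and $q_1=(1,0,\dots,0)$.

Call a path $(x,r)$ on $[0,1]$ \emph{feasible} if $x''$ is $384$-Lipschitz, $r'=Y$, $P=0$ along the path, and $(x,x',x'',r)$ vanishes at $0$ and $1$.

The zeros of $1+\gamma$ are common zeros of $f$ and $g$, so a trajectory from $q_0$ never meets them. It can therefore be parametrized by $t$. If it ends at $q_1$, then $z'=P\ge0$ forces $P=0$, and we obtain a feasible path.

Conversely, on a feasible path $|r_1|\le\sum|h|^{37}\le1$, the sum being over its bumps. Hence $|\gamma|\le\frac12$, and the path defines a trajectory from $q_0$ to $q_1$. By \eqref{eqn:duration}, its duration is $1-\Gamma$, where the \emph{saving} $\Gamma$ is given by
\begin{equation}\label{eqn:saving}
\Gamma=\int_0^1\frac\gamma{1+\gamma}\dd t,\qquad\text{and}\qquad\gamma-2\gamma^2\le\frac\gamma{1+\gamma}\le\gamma.
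\end{equation}

\paragraph{Excursions.}
An \emph{excursion} of a feasible path is a component of $\{r_1\ne0\}$. Every bump lies in an excursion, and $x=\gamma=0$ outside the excursions. So $\Gamma$ is the sum of the savings of the excursions. We call an excursion \emph{good} if it contains a positive bump of type $1$. On any other excursion $\gamma<0$.

\begin{lem}\label{lem:good}
A good excursion consists of finitely many positive bumps, possibly separated by pauses on which $x=0$ and $r$ is constant. The bumps are, in this order:
\begin{itemize}
\item one bump of type $1$, of some length $h_0$;
\item $k\ge0$ bumps of types $2+d_1,\dots,2+d_k$, where $d_j\in\{0,1\}$, the $j$-th one having length $2^{(j-1)/37}h_0$;
\item one bump of type $4$, of length $2^{k/37}h_0$, with midpoint $\sum_{j=1}^kd_j2^{j-1-k}$.
\end{itemize}
Conversely, every such chain obeys the rules, and $(x,x',x'',r)$ vanishes at both of its ends.
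\end{lem}
\begin{proof}
A positive bump of type $1$ starts with $r=0$, so it opens the excursion, and $r_1>0$ throughout. Hence all bumps of the excursion are positive, and no other one has type $1$. A bump of type $4$ ends with $r=0$, so it can only be the last one. Until then $r_1$ does not decrease. The bumps of types $2$ and $3$ thus have length at least $h_0$, and there are finitely many of them. Since $r_1$ returns to zero, a bump of type $4$ does occur.

After the first bump $r=(h_0^{37},0)$. A bump of type $2+d$ doubles $r_1$ and changes the ratio $r_2/r_1$ into $\frac12(r_2/r_1+d)$. The lengths and the midpoint are now read from the table of rules, and so is the converse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
The feasible paths form a compact subset of $C^2\times C^0$, which contains the zero path. The saving is continuous on this set. This proves (i).

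Fix a feasible path of maximal saving. We may keep any family of its good excursions and replace $(x,r)$ by zero elsewhere. The result is feasible, because $(x,x',x'',r)$ vanishes at the ends of good excursions. It follows that all excursions are good and have non-negative saving. In particular, $(x,r)=0$ outside the excursions.

\emph{There are no pauses.} On a pause $\gamma<0$. The rules and the register equations for types $1$, $2$, $3$ do not involve $t$, and neither does $\gamma$. So a pause can be closed by shifting the earlier bumps of its excursion to the right. This would increase the saving.

\emph{The excursions are short.} Consider an excursion with $k$ middle bumps, and let $h=2^{k/37}h_0$ be the length of its last bump. On the first half of that bump $r_1\ge h^{37}/2$. By \eqref{eqn:saving}, integrating over the excursion,
$$0\le\int\gamma\le\delta h_0^{74}-\tfrac1{32}h^{75}=h^{74}\big(\delta4^{-k}-\tfrac1{32}h\big).$$
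Thus $h\le32\,\delta\,4^{-k}$. The whole excursion has length at most
$$\Big(2+\sum_{j\ge1}2^{-j/37}\Big)h\le56h.$$
The midpoint of the last bump is one of the numbers $m2^{-k}$ with $0\le m<2^k$, and distinct excursions have distinct midpoints. So the total length of the excursions is at most
$$\sum_{k\ge0}2^k\cdot56\cdot32\,\delta\,4^{-k}=3584\,\delta<\eps.$$

\emph{The excursions are dense.} Suppose that an open interval $I\subset(0,1)$ meets none of them. Choose a point $m2^{-k}\in I$, and take for $d_1,\dots,d_k$ the binary digits of $m$, starting from the least significant one. For small $h_0$, the corresponding chain without pauses fits into $I$. On this chain
$$\int\gamma\ge c\,\delta h_0^{74}-C_kh_0^{75},\qquad\int\gamma^2\le C_kh_0^{147},$$
with $c>0$ and $C_k$ independent of $h_0$. By \eqref{eqn:saving}, its saving is positive for small $h_0$. Inserting it contradicts maximality.

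Let $Z$ be the complement of the excursions in $(0,1)$. We have shown that $Z$ is nowhere dense and that $|Z|\ge1-\eps$. Take $t\in Z$. Every interval $[t,t+\sigma)$ contains the left end of an excursion, and every interval $(t-\sigma,t]$ contains the right end of one. By \eqref{eqn:third}, every neighbourhood of $t$ contains an interval on which $x'''>5$ and an interval on which $x'''<-5$. Hence the control $u=x'''/384$ has no essential limit at $t$. Since $g\ne0$ along the trajectory, the trajectory is not $C^1$ near this point.

Finally, the true time is a bi-Lipschitz function of $t$. Its derivative $1/(1+\gamma)$ equals $1$ on $Z$, so the image of $Z$ has measure $|Z|\ge1-\eps$. This proves (ii).
\end{proof}

\begin{rem}
The switching set just found is nowhere dense, in agreement with \cite{Sussmann_weak}. It is not a Cantor set, since the junctions of bumps inside an excursion are isolated switchings. By \cite{BS}, the behaviour in Theorem \ref{thm:measure}, unlike that in Theorem \ref{thm:open}, cannot be stable under perturbations.
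\end{rem}

\appendix
\section{Rescaling at a free point}\label{app:nilpotent}

We prove the lemma used in Theorem \ref{thm:generic}. The argument is that of \cite{RS}, with extra directions added because the brackets need not span the tangent space. Let
$$f^\circ=\pa_t+y\pa_x+G^\circ\cdot\pa_z,\qquad g^\circ=\pa_y,$$
with $G^\circ$ as in \eqref{eqn:free}.

\begin{lem}\label{lem:nilpotent}
The origin is free for $(f^\circ,g^\circ)$. If $q_0$ is free for $(f,g)$, then there are charts centred at $q_0$ in which $(\sigma f,\sigma g)\to(f^\circ,g^\circ)$ as $\sigma\to0$, with all derivatives, uniformly on compact sets.
\end{lem}
\begin{proof}
Consider the model on $\R^{14}$, discarding the zero components of $G^\circ$. Give $t$ and $y$ weight $1$, give $x$ weight $2$, and give $z_j$ the weight of $G_j^\circ$ plus one. Both fields lower weights by one and all weights are at most five, so all brackets of length six vanish.

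The fields $f^\circ$, $g^\circ$ and $[g^\circ,f^\circ]$ span the directions $t,y,x$ modulo $\pa_z$. On fields $U(t,x,y)\cdot\pa_z$ they act as $D=\pa_t+y\pa_x$, $\pa_y$ and $\pa_x$, respectively. The Lie algebra contains such fields with $U=G^\circ_{yy}$ and with $U=DG^\circ_y-G^\circ_x$. Suppose that a vector $p$ annihilates all derivatives of these two at the origin. Then $(p\cdot G^\circ)_{yy}=0$, so $p\cdot G^\circ$ contains no monomial involving $y$. Next $(p\cdot G^\circ)_x=0$, so $p=0$.

The brackets thus span $\R^{14}$ at the origin. Hence the origin is free, and the model is locally the pair of left-invariant generators of the free nilpotent group of step five. The identification commutes with the dilations, so it is global.

Now let $Y_1,\dots,Y_{14}$ be the basic brackets of $f,g$, of lengths $w_i$. Let $s:(\R^{n-14},0)\to(M,q_0)$ be an embedding transverse to their span, and choose vector fields $Z_l$ with $Z_l(q_0)=\pa_ls(0)$. Put
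$$Y=\sum_i\sigma^{w_i}\xi_iY_i,\qquad\Phi_\sigma(\xi,\zeta)=\exp(Y)\big(s(\sigma^5\zeta)\big).$$
For small $\sigma$ this is a chart on any given ball. Expand in $\sigma$ the formula
$$\pa_{\xi_j}\Phi_\sigma=\int_0^1\big(\exp(\nu Y)_*\,\sigma^{w_j}Y_j\big)(\Phi_\sigma)\dd\nu.$$
Up to order five only brackets of length at most five occur, and their expressions in the $Y_i$ are the same as in the free Lie algebra. Therefore
$$\pa_{\xi_j}\Phi_\sigma=\sum_iA_{ij}(\xi)\,\sigma^{w_i}Y_i(\Phi_\sigma)+O(\sigma^6),\qquad\pa_{\zeta_l}\Phi_\sigma=\sigma^5Z_l(\Phi_\sigma)+O(\sigma^6).$$
Here $A(\xi)$ is the invertible matrix expressing the exponential coordinate fields of the free nilpotent group in its left-invariant frame, and $O(\sigma^6)$ stands for $\sigma^6$ times a smooth function of $(\sigma,\xi,\zeta)$.

So, in the frame $(\sigma^{w_i}Y_i,\sigma^5Z_l)$, the differential of $\Phi_\sigma$ converges smoothly to $\operatorname{diag}(A,\mathrm{Id})$. Inverting it, we see that the pull-backs of $\sigma f$ and $\sigma g$ converge to the left-invariant generators, with zero components in $\zeta$.
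\end{proof}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{Agrachev} A. A. Agrachev, Some open problems, in: ``Geometric Control Theory and Sub-Riemannian Geometry'', Springer INdAM Ser. \textbf{5} (2014), 1--13; arXiv:1304.2590.

\bibitem{AS} A. A. Agrachev and M. Sigalotti, On the local structure of optimal trajectories in $\R^3$, \emph{SIAM J. Control Optim.} \textbf{42} (2003), 513--531.

\bibitem{BS} F. Boarotto and M. Sigalotti, Time-optimal trajectories of generic control-affine systems have at worst iterated Fuller singularities, \emph{Ann. Inst. H. Poincar\'e C} \textbf{36} (2019), 327--346.

\bibitem{Duffin} R. J. Duffin, Rubel's universal differential equation, \emph{Proc. Nat. Acad. Sci. USA} \textbf{78} (1981), 4661--4662.

\bibitem{Felgenhauer} U. Felgenhauer, On stability of bang-bang type controls, \emph{SIAM J. Control Optim.} \textbf{41} (2003), 1843--1867.

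\bibitem{Filippov} A. F. Filippov, ``Differential Equations with Discontinuous Righthand Sides'', Kluwer, Dordrecht (1988).

\bibitem{Fuller} A. T. Fuller, Study of an optimum non-linear control system, \emph{J. Electronics Control} \textbf{15} (1963), 63--71.

\bibitem{Goh} B. S. Goh, Necessary conditions for singular extremals involving multiple control variables, \emph{SIAM J. Control} \textbf{4} (1966), 716--731.

\bibitem{JR} M. J\'o\'zwikowski and M. Rotkiewicz, Prototypes of higher algebroids with applications to variational calculus, arXiv preprint (2013).

\bibitem{Kupka} I. A. K. Kupka, The ubiquity of Fuller's phenomenon, in: ``Nonlinear Controllability and Optimal Control'', Dekker, New York (1990), 313--350.

\bibitem{RSS} T. Rossi, A. J. A. Schiavoni Piazza and A. Socionovo, Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds, arXiv:2603.23068 (2026).

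\bibitem{RS} L. P. Rothschild and E. M. Stein, Hypoelliptic differential operators and nilpotent groups, \emph{Acta Math.} \textbf{137} (1976), 247--320.

\bibitem{Rubel} L. A. Rubel, A universal differential equation, \emph{Bull. Amer. Math. Soc.} \textbf{4} (1981), 345--349.

\bibitem{Sussmann_plane} H. J. Sussmann, Time-optimal control in the plane, in: ``Feedback Control of Linear and Nonlinear Systems'', Lecture Notes in Control and Inform. Sci. \textbf{39}, Springer (1982), 244--260.

\bibitem{Sussmann_weak} H. J. Sussmann, A weak regularity theorem for real analytic optimal control problems, \emph{Rev. Mat. Iberoamericana} \textbf{2} (1986), 307--317.

\bibitem{ZB} M. I. Zelikin and V. F. Borisov, ``Theory of Chattering Control'', Birkh\"auser, Boston (1994).

\end{thebibliography}
\end{document}
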